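\documentclass[a4paper]{article}
\usepackage[a4paper,left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}_p}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cp}{\mathsf{c}_p}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Exact transport asymptotics for the occupation measure of ergodic diffusions, for every power of the distance.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a stationary elliptic diffusion on a compact space of dimension $d$, with invariant density $\mu$. We study the cost of transporting its occupation measure on $[0,T]$ to $\mu$, for the $p$-th power of the distance.

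For Brownian motion on the torus, Mariani and Trevisan \cite{MT} bounded this cost from above in terms of Brownian interlacements and conjectured that their bound is sharp. The case $p=2$ was proved in \cite{HGT}.

We prove the conjecture in its whole range: $d\ge5$ and $p>0$, or $d\in\{3,4\}$ and $p<(d-2)/2$. The result holds on closed manifolds and allows for a non-reversible drift, for reflection and for jumps. The cost, multiplied by $T^{p/(d-2)}$, converges in $L^1$ to a universal constant times $\int\mu^{1-p/(d-2)}$.

A step of the proof is the equality of the Dirichlet and Neumann constants of random optimal transport for every $p$. It also gives the exact asymptotics for independent samples with a non-uniform density.
\end{abstract}

\section{Introduction}
An ergodic diffusion is often known only through one long trajectory. This is the usual situation in molecular simulation, in Monte Carlo methods and in the statistics of continuous time models. The invariant law $\mu$ is then replaced by the occupation measure
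$$\mu_T:=\frac1T\int_0^T\delta_{X_t}\,dt .$$

Our aim is to find the exact size of the resulting error, measured by the transport cost
$$\W(\mu_T,\mu):=\inf_\pi\int\rho(z,y)^p\,\pi(dz,dy).$$
Here $\rho$ is the distance on the state space and $\pi$ ranges over the couplings of $\mu_T$ and $\mu$. For $p\ge1$ this is the $p$-th power of the Wasserstein distance.

The relevant length scale can be read from the literature on invariant density estimation \cite{DR,Strauch,AG}. Amorino and Gloter \cite{AG} prove, for jump diffusions in dimension $d\ge3$, that a bounded function $f$ with small support $U$ satisfies
\begin{equation}\label{eq:AG}
\operatorname{Var}\Big(\int_0^Tf(X_t)\,dt\Big)\le C\,T\,\|f\|_\infty^2\,|U|^{1+2/d}.
\end{equation}
They cut the integral of the covariance into short, intermediate and long times. These are controlled by contraction, by a bound on the transition density and by ergodicity, respectively. The splitting goes back to Dalalyan and Reiss \cite{DR}, and the version in \cite{AG} needs no reversibility. By \eqref{eq:AG}, $\mu_T$ resolves $\mu$ down to the scale $T^{-1/(d-2)}$.

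For $p=2$ on compact manifolds, Wang and Zhu \cite{WZ} found the exact asymptotics of $\E\W(\mu_T,\mu)$ when $d\le3$, and the order $T^{-2/(d-2)}$ when $d\ge5$. Dimension four is treated in \cite{TWZ}. Recent upper bounds for wider classes of processes are given in \cite{PP}.

The constant in high dimension is harder to obtain, because it is produced at the microscopic scale, where the problem cannot be linearised. Mariani and Trevisan \cite{MT} considered Brownian motion on the flat torus, in the range
\begin{equation}\label{eq:range}
\frac{d-2}{2}>\min(p,1).
\end{equation}
They bounded $\limsup T^{p/(d-2)}\,\E\W(\mu_T,\mu)$ by the cost per unit volume of Brownian interlacements in a large cube. They conjectured that equality holds, and raised the question of general diffusions on manifolds.

The obstruction is already present for independent samples. Upper bounds come from a Neumann problem, in which no mass may leave a cube. Lower bounds come from a Dirichlet problem, in which the boundary is a free reservoir. The two problems give two constants \cite{BB,DSS}, whose equality was conjectured in \cite{DSS}. For the uniform law on a cube only the Neumann problem is needed, and the limit exists for all $p\ge1$ when $d\ge3$ \cite{GT}.

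The closest earlier work is that of Huesmann, Goldman and Trevisan \cite{HGT}. They close the gap for $p=2$, by means of the stability theory of quadratic transport, and their results include Brownian motion on the torus. To our knowledge the exponents $p\ge1$, $p\neq2$, have remained open, and so has the case of general diffusions.

We prove that, in the whole range \eqref{eq:range},
\begin{equation}\label{eq:main}
T^{\frac{p}{d-2}}\,\W(\mu_T,\mu)\longrightarrow \cp(\I)\int\mu(x)^{1-\frac{p}{d-2}}\,dx\qquad\text{in }L^1 ,
\end{equation}
where $\cp(\I)\in(0,\infty)$ is the interlacement constant. The drift and the jumps enter the limit only through $\mu$.

The proof has two parts. First, we apply the splitting of \cite{AG} to every time gap in Kac's moment formula. This gives \eqref{eq:AG} for all moments, and it identifies the microscopic limit of $\mu_T$. Second, we show that the Dirichlet and Neumann constants agree for every $p$. Averaging Dirichlet plans over translations gives a stationary plan, as in Huesmann and Sturm \cite{HS}. Averaging this plan with its mirror image cancels the mean displacement at no cost. A plan with zero mean displacement can then be cut off near the boundary of a large domain at a negligible price.

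Cut-off arguments of this kind are familiar in homogenisation \cite{JKO} and for Coulomb gases \cite{SS}. The use of negative Sobolev norms to correct large scale errors follows \cite{AST,Ledoux,Peyre,GT}. We need no regularity or stability of optimal plans, and this is why $p=2$ plays no special role. We do not compute $\cp(\I)$, and we treat neither non-compact state spaces nor the matching of two samples.

Section \ref{S:model} lists the assumptions and Section \ref{S:constant} constructs the limit constant. The results are stated in Section \ref{S:main}. Section \ref{S:proba} proves those concerning the process, and Section \ref{S:transport} those concerning transport. Three lemmas are proved in the Appendix.

\section{Model assumptions}\label{S:model}
The exponent $p>0$ is fixed, and $q:=\max(p,2)$. The space $S$ is either a closed connected smooth Riemannian manifold of dimension $d$, or a convex body of $\R^d$ (compact, with non-empty interior). We write $\rho$ for its distance and $B(x,r)$ for its closed balls. Both the volume on $S$ and Lebesgue measure on $\R^d$ are denoted by $\lambda$, and $|U|:=\lambda(U)$. A function $g$ is identified with the measure $g\lambda$, and $\sigma(g):=\int g\,d\sigma$.

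For $x\in S$ we identify the tangent space isometrically with $\R^d$. We let $\log_x$ be a measurable right inverse of $\exp_x$ with $|\log_xy|=\rho(x,y)$; in a convex body, $\log_xy=y-x$. The \emph{blow-up} of a measure $\nu$ at $x$ is the measure on $\R^d$ given by
$$\nu^{\eps,x}(V):=\eps^{-d}\int_S V(\eps^{-1}\log_xy)\,\nu(dy).$$

Let $d\ge3$, and let $X$ be a stationary c\`adl\`ag Markov process on $S$ with transition densities $P_t(x,y)$ and invariant density $\mu$. We make three assumptions.

\medskip\noindent\textbf{A1 (Transition density)}: \textit{$P_t(x,y)\le Ct^{-d/2}$ for $0<t\le1$.}

\medskip\noindent\textbf{A2 (Ergodicity)}: \textit{$\mu$ is continuous and positive, and $|P_t(x,y)-\mu(y)|\le Ce^{-ct}$ for $t\ge1$.}

\medskip\noindent\textbf{A3 (Small scales)}: \textit{Let $x$ be an interior point of $S$ and $y\in\R^d$. If $X$ starts from $\exp_x(\eps y)$, then the finite dimensional laws of $(\eps^{-1}\log_xX_{\eps^2t})_{t\ge0}$ converge, as $\eps\to0$, to those of a standard Brownian motion started from $y$.}

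\medskip
These properties are classical for the diffusion with generator $\frac12\Delta+b$ on a closed manifold, where $b$ is any smooth vector field. They are also classical for reflected Brownian motion in a convex body. They hold as well on the flat torus for
$$dX_t=b(X_t)\,dt+dW_t+dJ_t,$$
where $b$ is Lipschitz and $J$ is an independent L\'evy process without Gaussian part. Indeed, given $J$, the process $X-J$ is a Brownian motion with a bounded time dependent drift. Its density satisfies two-sided Gaussian bounds and H\"older estimates that do not depend on $J$ \cite{Aronson}. This gives A1 and, by Doeblin's argument, A2. Finally $J_t/\sqrt t\to0$ in probability as $t\to0$, which gives A3.

We use the standard properties of $\W$ on finite measures of equal mass \cite{Villani}. It is homogeneous and subadditive in the pair of measures, and $\W^{\min(1,1/p)}$ is a distance. On compact sets it is continuous for weak convergence, and optimal plans can be chosen measurably.

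\section{Construction of the limit constant}\label{S:constant}
Let $\mathcal M$ be the space of Radon measures on $\R^d$, with the vague topology. For $\xi\in\mathcal M$ we define the shift, the mirror image and the dilation by
$$\theta_y\xi(U):=\xi(y+U),\qquad\check\xi(U):=\xi(-U),\qquad\xi^{(s)}(V):=s^d\int V(sy)\,\xi(dy).$$

\begin{definition}
A random measure $\xi$ on $\R^d$ is \emph{admissible} with exponent $\alpha$ if it is stationary and ergodic, $\E\xi=\lambda$, $\check\xi$ has the same law as $\xi$, and
\begin{equation}\label{eq:adm}
\|\xi(g)-\lambda(g)\|_{L^q(\PP)}\le Cr^{d-\alpha}
\end{equation}
for every Borel function $g$ with $|g|\le1$ that is supported in a ball of radius $r\ge1$.
\end{definition}

\begin{definition}
A \emph{balancing kernel} is a probability kernel $K(\xi,dv)$ from $\mathcal M$ to $\R^d$ such that, almost surely,
\begin{equation}\label{eq:bal}
\int_{\R^d}\int V(y+v)\,K(\theta_y\xi,dv)\,dy=\xi(V)\qquad\text{for all }V\in C_c(\R^d).
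\end{equation}
Its cost is $\E\int|v|^pK(\xi,dv)$. The infimum of the costs is denoted by $\cp(\xi)$.
\end{definition}

Thus $K$ sends Lebesgue measure onto $\xi$ in a translation equivariant way. We compare $\cp(\xi)$ with two problems in a convex body $\Omega$. The \emph{Neumann cost} is
$$\mathcal N(\xi,\Omega):=\W\Big(\xi|_\Omega,\frac{\xi(\Omega)}{|\Omega|}\lambda|_\Omega\Big).$$
The \emph{Dirichlet cost} $\mathcal D(\xi,\Omega)$ is the infimum of $\int|z-y|^p\pi(dz,dy)$ over the measures $\pi$ whose second marginal is $\lambda|_\Omega$ and whose first marginal is at most $\xi$ in the interior of $\Omega$. There is no constraint elsewhere. Projecting $z$ onto $\Omega$ shows that the infimum is attained by a plan on $\Omega\times\Omega$.

For $d\ge3$, let $G$ be the Green operator of standard Brownian motion. For $V$ bounded with compact support, set
$$a_k(V):=\int V\,G(V\,G(\cdots G V))\,d\lambda\qquad(k\text{ factors }V).$$
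The occupation measure $\I_u$ of Brownian interlacements at level $u>0$ satisfies
\begin{equation}\label{eq:laplace}
\E\, e^{\I_u(V)}=\exp\Big(u\sum_{k\ge1}a_k(V)\Big)\qquad\text{whenever }\|G|V|\|_\infty<1;
\end{equation}
see Sznitman \cite{Sz}. This formula is all that we use about interlacements. We write $\I:=\I_1$, and $\mathcal P$ for the Poisson point process of unit intensity.

\begin{lemma}\label{lem:adm}
$\I$ is admissible with exponent $(d-2)/2$, and $\mathcal P$ is admissible with exponent $d/2$. Moreover $\I_u$ has the law of $u\,\I^{(s)}$ with $s=u^{-1/(d-2)}$.
\end{lemma}

\section{Main results}\label{S:main}
\subsection{Asymptotics of the occupation measure}
We put $Q_t(x,y):=P_t(x,y)-\mu(y)$. The next lemma is the three-regime estimate of \cite{AG}, in a form that can be iterated.

\begin{lemma}\label{lem:split}
Under A1 and A2, for every Borel set $U$ and $0<\delta\le1$,
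$$\int_0^\infty\sup_x\int_U|Q_t(x,y)|\,dy\,dt\le C|U|^{2/d},\qquad\int_\delta^\infty\sup_x\int_U|Q_t(x,y)|\,dy\,dt\le C|U|\,\delta^{1-d/2}.$$
\end{lemma}

It controls $\mu_T$ at all scales above $T^{-1/(d-2)}$, and it determines its behaviour at that scale.

\begin{proposition}\label{prop:moments}
Assume A1 and A2, and let $\eps=T^{-1/(d-2)}$. For every even integer $n$ there is $C_n$ such that
$$\|\mu_T(g)-\mu(g)\|_{L^n(\PP)}\le C_n\,r^d(\eps/r)^{(d-2)/2}$$
for every Borel $g$ with $|g|\le1$ that is supported in a ball of radius $r\in[\eps,\diam S]$.
\end{proposition}

\begin{proposition}\label{prop:local}
Assume A1--A3, and let $\eps=T^{-1/(d-2)}$. For distinct interior points $x,x'$, the pair $(\mu_T^{\eps,x},\mu_T^{\eps,x'})$ converges in law to a pair of independent random measures distributed as $\I_{\mu(x)}$ and $\I_{\mu(x')}$.
\end{proposition}

Our main result is the following.

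\begin{theorem}\label{th:main}
Assume A1--A3 and \eqref{eq:range}. Then $0<\cp(\I)<\infty$ and
$$\lim_{T\to\infty}\E\,\Big|T^{\frac p{d-2}}\,\W(\mu_T,\mu)-\cp(\I)\int_S\mu^{1-\frac p{d-2}}\,d\lambda\Big|=0 .$$
Moreover $\cp(\I)=\lim_{L\to\infty}L^{-d}\,\E\,\mathcal N(\I,[0,L]^d)$.
\end{theorem}

The last limit is the constant in the upper bound of \cite{MT}. For Brownian motion on the unit torus we have $\mu=1$, so Theorem \ref{th:main} proves the conjecture made there.

\subsection{The Dirichlet and Neumann problems}
The transport part of the argument does not depend on the dynamics.

\begin{theorem}\label{th:cell}
Let $\xi$ be admissible with exponent $\alpha>\min(p,1)$. Then $\cp(\xi)<\infty$ and, for every convex body $\Omega$,
$$\lim_{L\to\infty}\frac{\E\,\mathcal D(\xi,L\Omega)}{|L\Omega|}=\lim_{L\to\infty}\frac{\E\,\mathcal N(\xi,L\Omega)}{|L\Omega|}=\cp(\xi).$$
Furthermore $\cp(\xi)>0$ unless $\xi=\lambda$ almost surely.
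\end{theorem}

The case $p<1$ is elementary; the substance of the theorem is in the case $p\ge1$.

We say that a random signed measure $\sigma$ on $S$ satisfies $(F_\eps)$ if
\begin{equation*}\tag{$F_\eps$}
\|\sigma(g)\|_{L^q(\PP)}\le C_0\,r^d(\eps/r)^\alpha
\end{equation*}
for every Borel $g$ with $|g|\le1$ that is supported in a ball of radius $r\in[\eps,\diam S]$. The constants $C_0$ and $\alpha$ never depend on $\eps$. The property is preserved when $\sigma$ is multiplied by a deterministic function bounded by $1$.

\begin{theorem}\label{th:transfer}
Let $\alpha>\min(p,1)$, let $\xi$ be admissible with exponent $\alpha$, and let $\mu$ and $s$ be continuous positive functions on $S$ with $\int\mu\,d\lambda=1$. Let $\nu_\eps$, $\eps\to0$, be random probability measures on $S$ such that:
\begin{enumerate}
\item $\nu_\eps-\mu$ satisfies $(F_\eps)$;
\item for distinct interior points $x,x'$, the blow-ups $\nu_\eps^{\eps,x}$ and $\nu_\eps^{\eps,x'}$ converge jointly in law to independent random measures distributed as $\mu(x)\xi^{(s(x))}$ and $\mu(x')\xi^{(s(x'))}$.
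\end{enumerate}
Then $\eps^{-p}\,\W(\nu_\eps,\mu)\to\cp(\xi)\int_Ss^p\mu\,d\lambda$ in $L^1$.
\end{theorem}

\begin{corollary}\label{cor:iid}
Let $d>2\min(p,1)$, and let $Y_1,Y_2,\dots$ be independent with a continuous positive density $\mu$ on $S$. Then
$$n^{p/d}\,\W\Big(\frac1n\sum_{i=1}^n\delta_{Y_i},\mu\Big)\longrightarrow\cp(\mathcal P)\int_S\mu^{1-p/d}\,d\lambda\qquad\text{in }L^1.$$
\end{corollary}

For these densities, the corollary replaces the pair of bounds of \cite{DSS} by a limit. It extends the corresponding quadratic result of \cite{HGT} to every $p$.

\section{Proofs for the occupation measure}\label{S:proba}
\subsection{Proof of Lemma \ref{lem:split}}
\begin{proof}
The integral $\int_U|Q_t(x,y)|\,dy$ is always at most $2$. It is at most $C|U|t^{-d/2}$ for $t\le1$, by A1, and at most $C|U|e^{-ct}$ for $t\ge1$, by A2. Since $d\ge3$, the last two bounds give the second inequality. For the first one, use the bound $2$ on $[0,\delta]$ and take $\delta=\min(|U|^{2/d},1)$.
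\end{proof}

\subsection{Proof of Proposition \ref{prop:moments}}
\begin{proof}
Let $F$ be bounded and $I:=\int_0^TF(X_t)\,dt$. We write $|t|$ for the sum of the coordinates of a vector of times. By stationarity and the Markov property,
$$\E I^n=n!\int_{\R_+^{n-1}}(T-|t|)_+\,\mu\big(FP_{t_1}(F\cdots P_{t_{n-1}}F)\big)\,dt .$$
We substitute $P_tf=Q_tf+\mu(f)$ in every gap. If $m-1$ gaps carry the term $\mu(f)$, the integrand factorises into $m$ clusters. Integrating over these $m-1$ gaps gives
\begin{equation}\label{eq:kac}
\E I^n=\sum_{m=1}^n\frac{n!}{m!}\sum_{k_1+\dots+k_m=n}\int\Big(T-\sum_j|t^j|\Big)_+^m\prod_{j=1}^m\Gamma_{k_j}(t^j)\,dt^1\cdots dt^m .
\end{equation}
Here $k_j\ge1$, $t^j\in\R_+^{k_j-1}$, $\Gamma_1:=\mu(F)$ and $\Gamma_k(t):=\mu(FQ_{t_1}(F\cdots Q_{t_{k-1}}F))$. Clearly
\begin{equation}\label{eq:cluster}
\int|\Gamma_k(t)|\,dt\le\mu(|F|)\,N(F)^{k-1},\qquad N(F):=\int_0^\infty\sup_x\int|Q_t(x,y)F(y)|\,dy\,dt .
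\end{equation}

Now take $F=g-\mu(g)$. Then $\mu(|F|)\le Cr^d$. Lemma \ref{lem:split}, applied to the ball and to $S$, gives $N(F)\le C(r^2+r^d)\le Cr^2$. Since $\Gamma_1=0$, only the terms with $m\le n/2$ remain in \eqref{eq:kac}. As $Tr^{d-2}=(r/\eps)^{d-2}\ge1$, we obtain
$$\E I^n\le C_n\sum_{m\le n/2}(Tr^d)^mr^{2(n-m)}\le C_n\,r^{2n}(Tr^{d-2})^{n/2}.$$
Dividing by $T^n$ gives the result.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
\begin{proof}
Let $V,V'\in C_c(\R^d)$ and
$$F(y):=\eps^{-2}\big(V(\eps^{-1}\log_xy)+V'(\eps^{-1}\log_{x'}y)\big).$$
Since $T\eps^{d-2}=1$, we have $I=\mu_T^{\eps,x}(V)+\mu_T^{\eps,x'}(V')$. The support of $F$ has volume at most $C\eps^d$. Hence $T\mu(|F|)\le C$ and, by Lemma \ref{lem:split}, $N(F)\le C$.

Fix $R\ge1$. By the second bound of Lemma \ref{lem:split}, the times with a coordinate larger than $R\eps^2$ contribute at most $C_kR^{1-d/2}$ to $T\int|\Gamma_k|$. On the remaining times, $1-\sum_j|t^j|/T$ tends to $1$ uniformly. There we may also replace each $Q$ by $P$ in $T\int\Gamma_k$, with an error that tends to $0$, because $R\eps^2\mu(|F|)\to0$.

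We now rescale time by $\eps^2$ and space by $\eps$, around $x$ and around $x'$. By A3, the process started near one of these points does not see the other one in the limit. Bounded convergence gives
$$T\int_{[0,R\eps^2]^{k-1}}\Gamma_k(t)\,dt\longrightarrow\mu(x)a_k^R(V)+\mu(x')a_k^R(V'),$$
where $a_k^R$ is defined as $a_k$, with $G$ replaced by the Brownian semigroup integrated over $[0,R]$.

Let $R\to\infty$ and put $b_k:=\mu(x)a_k(V)+\mu(x')a_k(V')$. By \eqref{eq:kac}, $\E I^n/n!$ converges to the coefficient of $z^n$ in $\exp(\sum_kb_kz^k)$. By \eqref{eq:laplace}, this is the moment generating function, finite near $0$, of the sum of independent copies of $\I_{\mu(x)}(V)$ and $\I_{\mu(x')}(V')$. The method of moments gives the convergence in law of $I$. As $V$ and $V'$ are arbitrary, the random measures converge jointly.
\end{proof}

\subsection{Proofs of Theorem \ref{th:main} and Corollary \ref{cor:iid}}
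\begin{proof}
For Theorem \ref{th:main}, apply Theorem \ref{th:transfer} with $\xi=\I$, $\alpha=(d-2)/2$, $\eps=T^{-1/(d-2)}$ and $s=\mu^{-1/(d-2)}$. Its hypotheses hold by Lemma \ref{lem:adm} and Propositions \ref{prop:moments} and \ref{prop:local}. The statements on $\cp(\I)$ follow from Theorem \ref{th:cell}; note that $\I(V)$ has variance $2a_2(V)>0$ for $V\ne0$.

For the corollary, take $\xi=\mathcal P$, $\alpha=d/2$, $\eps=n^{-1/d}$ and $s=\mu^{-1/d}$. The first hypothesis follows from Rosenthal's inequality, since $nr^d\ge1$. The second one is the Poisson limit theorem.
\end{proof}

\section{Proofs of the transport results}\label{S:transport}
We first introduce two tools. Let $\mu$ be a continuous positive function on $S$. For $p\ge1$, with conjugate exponent $p'$, we set
$$\|\sigma\|_*:=\sup\{\sigma(\phi):\ \phi\text{ Lipschitz},\ \mu(\phi)=0,\ \|\nabla\phi\|_{p'}\le1\}.$$
This seminorm vanishes on the multiples of $\mu$. The following inequality is known \cite{Peyre,Ledoux,GT}; the Appendix recalls its proof.

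\begin{lemma}\label{lem:peyre}
Let $p\ge1$ and $\kappa>0$, and let $f\ge0$ be a function with the same mass as $\kappa\mu$. Then $\W(f,\kappa\mu)\le p^p(\kappa\min\mu)^{1-p}\|f\|_*^p$.
\end{lemma}

The second tool is an average over sliding windows. For $r>0$ let
$$w_x(y):=\frac{1_{B(x,r)}(y)}{|B(y,r)|},\qquad A_r\sigma:=\int_S\frac{\sigma(w_x)}{\mu(w_x)}\,w_x\mu\;dx .$$
Since $\int w_x(y)\,dx=1$, the operator $A_r$ preserves mass and $A_r\mu=\mu$. For $r\ge\diam S$, $A_r\sigma$ is a multiple of $\mu$. For $r\le2\diam S$, $A_r\sigma$ has density $\int k_r(\cdot,y)\,\sigma(dy)$, where
\begin{equation}\label{eq:kernel}
0\le k_r(z,y)\le Cr^{-d}\,1_{\{\rho(z,y)\le2r\}} .
\end{equation}
We write $U^r$ for the $r$-neighbourhood of $U$ in $S$.

\begin{lemma}\label{lem:smooth}
Let $\alpha>\min(p,1)$ and $0<r\le\diam S$. The following bounds hold with constants that depend only on $S,\mu,p,\alpha$ and $C_0$.
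\begin{enumerate}
\item[(i)] For $\nu\ge0$, $\W(\nu,A_r\nu)\le(2r)^p\nu(S)$.
\item[(ii)] If $p\ge1$, then $\|g\|_*\le C\|g\|_p$ and $\|g-A_rg\|_*\le Cr\|g\|_p$.
\item[(iii)] Let $p\ge1$ and $r\ge\eps$. If $\sigma$ satisfies $(F_\eps)$ and is carried by a deterministic set $U$, then
$$\big(\E\|A_r\sigma\|_*^p\big)^{1/p}\le C\eps\sum_{k\ge0}\Big(\frac{\eps}{2^kr}\Big)^{\alpha-1}\big|U^{2^{k+1}r}\big|^{1/p}.$$
\item[(iv)] Let $r\ge\eps$. If $\nu\ge0$, $\nu-\mu$ satisfies $(F_\eps)$ and $\kappa:=\nu(S)/\mu(S)$, then
$$\E\,\W(A_r\nu,\kappa\mu)\le C\eps^p(\eps/r)^\vartheta,$$
where $\vartheta=p(\alpha-1)$ for $p\ge1$ and $\vartheta=\alpha-p$ for $p<1$. In both cases $\vartheta>0$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{th:cell}}
\begin{proof}
We write $\Omega_L:=L\Omega$, $\mathsf d(L):=\E\,\mathcal D(\xi,\Omega_L)/|\Omega_L|$ and $\mathsf n(L):=\E\,\mathcal N(\xi,\Omega_L)/|\Omega_L|$. The law of $\xi$ is denoted by $\PP$, and the mass of a plan $\pi$ by $|\pi|$.

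\medskip\noindent\emph{Step 1: from finite plans to a balancing kernel.}
Let $\pi_L^\xi$ be plans depending measurably on $\xi$. Suppose that the second marginal of $\pi_L^\xi$ is at most $\lambda|_{\Omega_L}$, that its first marginal is at most $\xi$ in the interior of $\Omega_L$, and that $\E|\pi_L^\xi|/|\Omega_L|\to1$. We claim that
\begin{equation}\label{eq:step1}
\cp(\xi)\le\liminf_{L\to\infty}\frac1{|\Omega_L|}\,\E\int|z-y|^p\,\pi_L^\xi(dz,dy).
\end{equation}
We may work along a sequence on which the right-hand side is a finite limit. Write $\pi_L^\xi$ as the image of $H_L(\xi,y,dv)\,dy$ under $(y,v)\mapsto(y+v,y)$, with a sub-probability kernel $H_L$, and define
$$K_L(\xi,\cdot):=\frac1{|\Omega_L|}\int_{\Omega_L}H_L(\theta_{-y}\xi,y,\cdot)\,dy .$$
By stationarity, $\E\int|v|^pK_L(\xi,dv)$ is the normalised cost in \eqref{eq:step1}. The measures $\PP(d\xi)K_L(\xi,dv)$ are therefore tight. Their first marginals are at most $\PP$ and their masses tend to $1$. A subsequence thus converges weakly to $\PP(d\xi)K(\xi,dv)$, where $K$ is a probability kernel. By lower semicontinuity, the cost of $K$ is at most the right-hand side of \eqref{eq:step1}.

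It remains to check \eqref{eq:bal}. Let $V,\psi\in C_c(\R^d)$ be non-negative, with $\psi\le1$. A change of variables gives
$$\iint V(y+v)\psi(v)\,K_L(\theta_y\xi,dv)\,dy=\frac1{|\Omega_L|}\int_{\R^d}\int V(a+z)\psi(z-y)\,\pi_L^{\theta_a\xi}(dz,dy)\,da .$$
The part where $z$ is interior to $\Omega_L$ is at most
$$\frac1{|\Omega_L|}\iint1_{\Omega_L}(z-a)V(z)\,\xi(dz)\,da=\xi(V).$$
In the other part, $y$ lies at a bounded distance from $\partial\Omega_L$ and $a+y$ is bounded. That part is therefore at most $C_{V,\psi}/L$.

Multiply by a bounded continuous function $\Phi(\xi)\ge0$ and take expectations. By stationarity,
$$\iint\Big[\psi(v)\int\Phi(\theta_{-y}\xi)V(y+v)\,dy\Big]K_L(\xi,dv)\,\PP(d\xi)\le\E[\Phi(\xi)\xi(V)]+O(1/L).$$
The bracket is bounded and continuous in $(\xi,v)$, so we can let $L\to\infty$, and then $\psi\uparrow1$. As $\Phi$ is arbitrary, the left-hand side of \eqref{eq:bal} is almost surely at most $\xi(V)$. Both sides have expectation $\lambda(V)$, so they are equal. Using a countable dense family of functions $V$, we get \eqref{eq:bal}, and \eqref{eq:step1} follows.

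We apply \eqref{eq:step1} to the optimal Dirichlet plans. We also apply it to the optimal Neumann plans multiplied by $\min(1,1/\kappa)$, where $\kappa:=\xi(\Omega_L)/|\Omega_L|$ tends to $1$ in $L^1$. This gives
$$\cp(\xi)\le\liminf\mathsf d(L),\qquad\cp(\xi)\le\liminf\mathsf n(L).$$
Conversely, a balancing kernel restricted to $y\in\Omega_L$ is a competitor for the Dirichlet problem, so $\mathsf d(L)\le\cp(\xi)$. We are left to prove that $\cp(\xi)$ is finite and that $\limsup\mathsf n(L)\le\cp(\xi)$.

\medskip\noindent\emph{Step 2: rescaling.}
Set $\eps:=1/L$ and $\nu:=\xi^{(\eps)}|_\Omega$. We use the tools above with $S=\Omega$ and $\mu=1$. By \eqref{eq:adm}, $\nu-\lambda$ satisfies $(F_\eps)$, and
$$\mathsf n(L)=\frac{\eps^{-p}}{|\Omega|}\,\E\,\W(\nu,\kappa\lambda).$$
Parts (i) and (iv) of Lemma \ref{lem:smooth}, with $r=\eps$, show that $\mathsf n(L)$ is bounded as $L\to\infty$. Hence $\cp(\xi)<\infty$.

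Let $K$ be a balancing kernel of finite cost $c$, and put $K_y:=K(\theta_{y/\eps}\xi,\cdot)$. Then \eqref{eq:bal} becomes
\begin{equation}\label{eq:bal2}
\xi^{(\eps)}(V)=\int_{\R^d}\int V(y+\eps v)\,K_y(dv)\,dy .
\end{equation}
It is enough to show that $\limsup\eps^{-p}\,\E\,\W(\nu,\kappa\lambda)\le c\,|\Omega|$.

\medskip\noindent\emph{Step 3: the case $p<1$.}
In \eqref{eq:bal2} keep the pairs $(y+\eps v,y)$ that lie in $\Omega\times\Omega$. They form a plan $\pi$ of expected cost at most $c|\Omega|\eps^p$. Moreover
$$\E(\nu(\Omega)-|\pi|)=\E(|\Omega|-|\pi|)\le C\,\E\int\min(1,\eps|v|)\,K(\xi,dv)=o(\eps^p).$$
The last equality holds by dominated convergence, since $\eps^{-p}\min(1,\eps|v|)$ is at most $|v|^p$ and tends to $0$. The plan $\min(1,\kappa)\pi$ has marginals below $\nu$ and $\kappa\lambda$. It leaves a mass at most $(\nu(\Omega)-|\pi|)+(|\Omega|-|\pi|)$, which we transport arbitrarily. This proves the claim.

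\medskip\noindent\emph{Step 4: centring, for $p\ge1$.}
Define $\check K(\xi,U):=K(\check\xi,-U)$. The mirror image of $\theta_y\xi$ is $\theta_{-y}\check\xi$, and $\check\xi$ has the law of $\xi$. It follows that $\check K$ is a balancing kernel of cost $c$. So is $(K+\check K)/2$, because both the constraint and the cost are linear in the kernel. We may therefore assume that
\begin{equation}\label{eq:centred}
\bar v(\xi):=\int v\,K(\xi,dv)\in L^p(\PP)\qquad\text{satisfies}\qquad\E\,\bar v=0 .
\end{equation}

\medskip\noindent\emph{Step 5: the cut-off.}
Let $\chi$ be smooth, with $0\le\chi\le1$ and compact support in the interior of $\Omega$. Put $\omega:=1-\chi$ on $\Omega$, and let $U\subset\Omega$ be the support of $\omega$. We can make $|U|$ as small as we wish. The function $\chi$ is fixed while $\eps\to0$. Define
$$h(y):=\int\chi(y+\eps v)\,K_y(dv),\qquad\tau:=\int_{\R^d\setminus\Omega}h(y)\,dy .$$
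By \eqref{eq:bal2}, the measure $\chi(y+\eps v)K_y(dv)\,dy$ gives a plan between $\chi\nu$ and $h$. If $\delta>0$ is the distance from the support of $\chi$ to $\partial\Omega$, then
$$\E\tau\le|\Omega|\;\E\, K(\xi,\{\eps|v|\ge\delta\})=o(\eps^p),$$
since the cost of $K$ is finite. We redirect the mass $\tau$ to the uniform distribution on $\Omega$, at a cost of at most $\tau(\diam\Omega)^p$. The rest of $\nu$, which is $\omega\nu$, is sent to $A_\eps(\omega\nu)$. In this way $\nu$ is transported to the function
$$f:=h+\tau/|\Omega|+A_\eps(\omega\nu)\qquad\text{on }\Omega,$$
and Lemma \ref{lem:smooth}(i) gives
\begin{equation}\label{eq:first}
\limsup_{\eps\to0}\eps^{-p}\,\E\,\W(\nu,f)\le c\,|\Omega|+2^p|U| .
\end{equation}

\medskip\noindent\emph{Step 6: the function $f$ is almost constant.}
Up to an additive constant, which the seminorm ignores,
$$f=A_\eps\big(\omega(\nu-\lambda)\big)+(A_\eps\omega-\omega)+(h-\chi).$$
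Apply Lemma \ref{lem:smooth}(iii) to the first term. Since $\alpha>1$ and $U$ is closed, dominated convergence in the series gives
$$\limsup_{\eps\to0}\eps^{-p}\,\E\|A_\eps(\omega(\nu-\lambda))\|_*^p\le C|U| .$$
By Lemma \ref{lem:smooth}(ii), $\eps^{-p}\|A_\eps\omega-\omega\|_*^p\le C|U|$. In both bounds, $C$ does not depend on $\chi$.

For the third term, Taylor's formula gives $\eps^{-1}(h-\chi)=g_\eps+e_\eps$, where
$$g_\eps(y):=\nabla\chi(y)\cdot\bar v(\theta_{y/\eps}\xi),\qquad|e_\eps(y)|\le C_\chi\int\min(|v|,\eps|v|^2)\,K_y(dv).$$
By Jensen's inequality, stationarity and dominated convergence, $\E\|e_\eps\|_p^p\to0$. Next, for fixed $r>0$, Lemma \ref{lem:smooth}(ii) gives
$$\|g_\eps\|_*\le Cr\|g_\eps\|_p+C\|A_rg_\eps\|_p ,$$
and $\E\|g_\eps\|_p^p$ does not depend on $\eps$. By \eqref{eq:centred} and the mean ergodic theorem,
$$\int\varphi(y)\,\bar v(\theta_{y/\eps}\xi)\,dy\longrightarrow0\qquad\text{in }L^p(\PP)$$
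when $\varphi$ is the indicator of a box. By density, the same holds for every $\varphi\in L^1(\R^d)$. Therefore $\E|A_rg_\eps(z)|^p\to0$ for each $z$, and these expectations are bounded by \eqref{eq:kernel}. Letting $\eps\to0$ and then $r\to0$, we obtain $\E\|g_\eps\|_*^p\to0$. Altogether,
$$\limsup_{\eps\to0}\eps^{-p}\,\E\|f\|_*^p\le C|U| .$$

On the event $\{\kappa\ge1/2\}$ we apply Lemma \ref{lem:peyre}. On its complement $\W(f,\kappa\lambda)\le C$, and this complement has probability $O(\eps^{\alpha p})=o(\eps^p)$ by $(F_\eps)$. Hence
$$\limsup_{\eps\to0}\eps^{-p}\,\E\,\W(f,\kappa\lambda)\le C|U| .$$
Together with \eqref{eq:first} and the triangle inequality, this yields
$$\limsup_{\eps\to0}\big(\eps^{-p}\,\E\,\W(\nu,\kappa\lambda)\big)^{1/p}\le(c|\Omega|+2^p|U|)^{1/p}+C|U|^{1/p}.$$
Letting $|U|\to0$ proves the claim of Step 2.

\medskip\noindent\emph{Step 7: positivity.}
For a Lipschitz function $V$ with compact support and any balancing kernel, \eqref{eq:bal} gives
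$$\E|\xi(V)-\lambda(V)|\le C_V\,\E\int\min(1,|v|)\,K(\xi,dv).$$
If $\cp(\xi)=0$, the right-hand side can be made arbitrarily small, so $\xi=\lambda$ almost surely.
\end{proof}

\subsection{Proof of Theorem \ref{th:transfer}}
\begin{proof}
Write $\nu=\nu_\eps$, $\xi_x:=\mu(x)\xi^{(s(x))}$ and $\ell:=\cp(\xi)\int s^p\mu\,d\lambda$. Let $B_L$ be the Euclidean ball of radius $L\ge1$ centred at $0$, and let $\mathsf n$ and $\mathsf d$ be as above, with $\Omega=B_1$. We use windows of radius $r=L\eps$.

Fix $L$ and an interior point $x$, and let $\eps\to0$. In the coordinates $\eps^{-1}\log_x$, the distance $\rho/\eps$ converges locally uniformly to the Euclidean distance. The density of the blow-up of $\mu$ converges locally uniformly to $\mu(x)$. Finally, $\eps^dw_x\to1/|B_L|$ uniformly on the window.

\medskip\noindent\emph{Upper bound.}
Since $\nu=\int w_x\nu\,dx$, subadditivity gives
$$\eps^{-p}\,\W(\nu,A_r\nu)\le\int_SY_\eps(x)\,dx,\qquad Y_\eps(x):=\eps^{-p}\,\W\Big(w_x\nu,\frac{\nu(w_x)}{\mu(w_x)}w_x\mu\Big).$$
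We have $Y_\eps(x)\le(2L)^p\nu(w_x)$. By $(F_\eps)$, $Y_\eps(x)$ is thus bounded in $L^2(\PP)$, uniformly in $x$ and $\eps$.

Almost surely $\xi_x(\partial B_L)=0$. By the continuity of $\W$, $Y_\eps(x)$ converges in law to $\mathcal N(\xi_x,B_L)/|B_L|$. By scaling, this limit has mean $\mu(x)s(x)^p\,\mathsf n(L/s(x))$. At two distinct points the limits are independent. So, for every $R$, the variance of $\int\min(Y_\eps(x),R)\,dx$ tends to $0$ by dominated convergence. The $L^2$ bound removes the truncation, and we obtain
$$\int_SY_\eps(x)\,dx\longrightarrow\ell_L:=\int_S\mu\,s^p\,\mathsf n(L/s)\,d\lambda\qquad\text{in }L^1 .$$
Since $s$ is bounded, Theorem \ref{th:cell} gives $\ell_L\to\ell$ as $L\to\infty$.

For $\delta>0$, the triangle inequality implies
$$\W(\nu,\mu)\le(1+\delta)\,\W(\nu,A_r\nu)+C_\delta\,\W(A_r\nu,\mu).$$
By Lemma \ref{lem:smooth}(iv),
$$\limsup_{\eps\to0}\E\big(\eps^{-p}\W(\nu,\mu)-\ell\big)_+\le\big((1+\delta)\ell_L-\ell\big)_++C_\delta L^{-\vartheta}.$$
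Letting $L\to\infty$ and then $\delta\to0$, we get
\begin{equation}\label{eq:upper}
\E\big(\eps^{-p}\W(\nu,\mu)-\ell\big)_+\longrightarrow0 .
\end{equation}

\medskip\noindent\emph{Lower bound.}
Let $\pi$ be an optimal plan between $\nu$ and $\mu$, chosen as a measurable function of $\nu$. Then
$$\eps^{-p}\,\W(\nu,\mu)=\int_SZ_\eps(x)\,dx,\qquad Z_\eps(x):=\eps^{-p}\int w_x(y)\,\rho(z,y)^p\,\pi(dz,dy).$$
Fix an interior point $x$ and a sequence $\eps\to0$. The blow-up $\nu^{\eps,x}$ determines $\nu$. By Skorokhod's theorem, we may thus compute $\E Z_\eps(x)$ on a space where $\nu^{\eps,x}\to\xi_x$ almost surely.

Fix an outcome and a subsequence along which $Z_\eps(x)$ converges to its lower limit, which we may suppose finite. Let $\hat\pi_\eps$ be the image of $\eps^{-d}1_{B(x,r)}(y)\,\pi(dz,dy)$ under $\eps^{-1}\log_x$ in both variables. Its second marginal converges to $\mu(x)\lambda|_{B_L}$, and its first marginal is at most $\nu^{\eps,x}$. The measures $\hat\pi_\eps$ are tight, because $Z_\eps(x)$ is bounded and $\rho(z,y)/\eps\ge|\eps^{-1}\log_xz|-L$.

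Any limit point has second marginal $\mu(x)\lambda|_{B_L}$ and first marginal at most $\xi_x$. After division by $\mu(x)$ it is a competitor for the Dirichlet problem. Lower semicontinuity of the cost gives
$$\liminf_{\eps\to0} Z_\eps(x)\ge\frac{\mu(x)}{|B_L|}\,\mathcal D\big(\xi_x/\mu(x),B_L\big).$$
The right-hand side has mean $\mu(x)s(x)^p\,\mathsf d(L/s(x))$. Fatou's lemma, applied to the expectation and then to the integral in $x$, yields
$$\liminf_{\eps\to0}\eps^{-p}\,\E\,\W(\nu,\mu)\ge\int_S\mu\,s^p\,\mathsf d(L/s)\,d\lambda .$$
By Theorem \ref{th:cell}, the right-hand side tends to $\ell$ as $L\to\infty$. Together with \eqref{eq:upper} and the identity $|u|=2u_+-u$, this proves the convergence in $L^1$.
\end{proof}

\appendix
\section{Appendix}
\subsection{Proof of Lemma \ref{lem:adm}}
\begin{proof}
By \eqref{eq:laplace}, the cumulants of $\I(V)$ are $k!\,a_k(V)$, and they determine its law. In particular $\E\I=\lambda$. The $a_k$ are invariant under isometries, which gives stationarity and mirror symmetry. The identity
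$$a_k\big(us^dV(s\,\cdot)\big)=u\,(us^{d-2})^{k-1}a_k(V)$$
gives the scaling property.

The Green function vanishes at infinity, so $a_k(V+V'(\cdot-y))\to a_k(V)+a_k(V')$ as $|y|\to\infty$. Hence $(\I,\theta_y\I)$ converges in law to an independent pair. Thus $\I$ is mixing, and therefore ergodic.

If $|g|\le1$ is supported in a ball of radius $r\ge1$, then $|a_k(g)|\le C^kr^{d+2(k-1)}$. A central moment of even order $n$ is a sum of products of $m\le n/2$ cumulants of total order $n$. Each product is at most $C_nr^{dm+2(n-m)}\le C_nr^{n(d+2)/2}$. This is \eqref{eq:adm} with $\alpha=(d-2)/2$.

For $\mathcal P$ the cumulants are $\int g^k\,d\lambda=O(r^d)$, which gives $\alpha=d/2$. The other properties are classical.
\end{proof}

\subsection{Proof of Lemma \ref{lem:peyre}}
\begin{proof}
For $p=1$ this is the Kantorovich--Rubinstein duality. Let $p>1$ and $m:=\kappa\min\mu$. For a Lipschitz function $\phi$, set
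$$\phi_t(x):=\inf_y\Big\{\phi(y)+\frac{\rho(x,y)^p}{p\,t^{p-1}}\Big\}.$$
This function is Lipschitz in $(t,x)$ and satisfies $\partial_t\phi_t=-|\nabla\phi_t|^{p'}/p'$ almost everywhere. By Kantorovich duality, $\W(f,\kappa\mu)/p$ is the supremum over $\phi$ of $\int\phi_1\kappa\mu-\int\phi f$; see \cite{Villani}.

Put $f_t:=(1-t^p)f+t^p\kappa\mu$, so that $f_t\ge t^pm$. By Young's inequality,
$$\frac d{dt}\int\phi_tf_t\le pt^{p-1}\|f\|_*\|\nabla\phi_t\|_{p'}-\frac{t^pm}{p'}\|\nabla\phi_t\|_{p'}^{p'}\le\frac{p^p}{p}\,m^{1-p}\|f\|_*^p .$$
Integrating over $t\in[0,1]$ concludes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:smooth}}
\begin{proof}
Part (i) holds because $A_r$ moves mass by at most $2r$.

Let $(x_i)$ be a maximal $r$-separated family, and let $(S_i)$ be a Borel partition of $S$ with $S_i\subset B(x_i,r)$. Suppose that $p\ge1$, and that the functions $g_i$ have zero integral and are supported in $B(x_i,5r)$. The Poincar\'e inequality on $S$ reads
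$$\inf_{c\in\R}\|\phi-c\|_{L^{p'}(B(x_i,5r))}\le Cr\|\nabla\phi\|_{L^{p'}(B(x_i,Cr))},$$
and the balls on the right have bounded overlap. H\"older's inequality then gives
\begin{equation}\label{eq:pieces}
\Big\|\sum_ig_i\Big\|_*\le Cr\Big(\sum_i\|g_i\|_p^p\Big)^{1/p}.
\end{equation}

The first bound in (ii) follows from the global Poincar\'e inequality. For the second one, apply \eqref{eq:pieces} to $g_i=g1_{S_i}-A_r(g1_{S_i})$. The operator $A_r$ is bounded on $L^p$ by \eqref{eq:kernel}.

For (iii), write $(A_r-A_{2r})\sigma=\sum_ig_i$ with $g_i:=(A_r-A_{2r})(1_{S_i}\sigma)$. By \eqref{eq:kernel} and $(F_\eps)$,
\begin{equation}\label{eq:gi}
\|g_i(z)\|_{L^q(\PP)}\le C(\eps/r)^\alpha\qquad\text{for every }z .
\end{equation}
At most $Cr^{-d}|U^{2r}|$ of the cells $S_i$ meet $U$, and $g_i=0$ for the others. Hence \eqref{eq:pieces} gives
$$\big(\E\|(A_r-A_{2r})\sigma\|_*^p\big)^{1/p}\le Cr(\eps/r)^\alpha|U^{2r}|^{1/p}.$$
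We sum this bound over the radii $2^kr\le\diam S$. The last average is a multiple of $\mu$ and has zero seminorm, so (iii) follows.

For (iv) with $p\ge1$, note that $\|A_r\nu\|_*=\|A_r(\nu-\mu)\|_*$. On $\{\kappa\ge1/2\}$ we use Lemma \ref{lem:peyre} and (iii) with $U=S$. On the complement the cost is bounded, and the probability is at most $C\eps^{\alpha p}\le C\eps^p(\eps/r)^\vartheta$.

For $p<1$, the cost $\W(A_r\nu,\kappa\mu)$ is the supremum of $(A_r\nu-\kappa\mu)(\phi)$ over the functions with $|\phi(z)-\phi(y)|\le\rho(z,y)^p$. The same telescoping sum, with $\sigma=\nu-\mu$, writes $A_r\nu-\kappa\mu$ as the sum of the pieces $g_i$ over all radii $2^kr$. A piece at radius $2^kr$ contributes at most $C(2^kr)^p\|g_i\|_1$. By \eqref{eq:gi},
$$\E\,\W(A_r\nu,\kappa\mu)\le C\sum_{k\ge0}(2^kr)^p\Big(\frac{\eps}{2^kr}\Big)^\alpha\le C\eps^p(\eps/r)^{\alpha-p}.\qedhere$$
\end{proof}

\begin{thebibliography}{99}
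\bibitem{AST} Ambrosio, L., Stra, F., Trevisan, D. (2019). A PDE approach to a 2-dimensional matching problem. Probab. Theory Relat. Fields, 173.

\bibitem{AG} Amorino, C., Gloter, A. (2020). Invariant density adaptive estimation for ergodic jump diffusion processes over anisotropic classes. arXiv preprint.

\bibitem{Aronson} Aronson, D. G. (1968). Non-negative solutions of linear parabolic equations. Ann. Scuola Norm. Sup. Pisa, 22.

\bibitem{BB} Barthe, F., Bordenave, C. (2013). Combinatorial optimization over two random point sets. S\'eminaire de Probabilit\'es XLV, Springer.

\bibitem{DR} Dalalyan, A., Reiss, M. (2007). Asymptotic statistical equivalence for ergodic diffusions: the multidimensional case. Probab. Theory Relat. Fields, 137.

\bibitem{DSS} Dereich, S., Scheutzow, M., Schottstedt, R. (2013). Constructive quantization: approximation by empirical measures. Ann. Inst. H. Poincar\'e Probab. Statist., 49.

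\bibitem{GT} Goldman, M., Trevisan, D. (2021). Convergence of asymptotic costs for random Euclidean matching problems. Probab. Math. Phys., 2.

\bibitem{HGT} Huesmann, M., Goldman, M., Trevisan, D. (2024). Asymptotics for random quadratic transportation costs. arXiv preprint.

\bibitem{HS} Huesmann, M., Sturm, K.-T. (2013). Optimal transport from Lebesgue to Poisson. Ann. Probab., 41.

\bibitem{JKO} Jikov, V. V., Kozlov, S. M., Oleinik, O. A. (1994). Homogenization of differential operators and integral functionals. Springer.

\bibitem{Ledoux} Ledoux, M. (2017). On optimal matching of Gaussian samples. Zap. Nauchn. Sem. POMI, 457.

\bibitem{MT} Mariani, M., Trevisan, D. (2023). Wasserstein asymptotics for Brownian motion on the flat torus and Brownian interlacements. arXiv preprint.

\bibitem{PP} Pag\`es, G., Panloup, F. (2026). Convergence rate of the occupation measure of classes of ergodic processes toward their invariant distribution in mean Wasserstein distance. arXiv:2605.05986.

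\bibitem{Peyre} Peyre, R. (2018). Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance. ESAIM Control Optim. Calc. Var., 24.

\bibitem{SS} Sandier, E., Serfaty, S. (2015). 2D Coulomb gases and the renormalized energy. Ann. Probab., 43.

\bibitem{Strauch} Strauch, C. (2018). Adaptive invariant density estimation for ergodic diffusions over anisotropic classes. Ann. Statist., 46.

\bibitem{Sz} Sznitman, A.-S. (2013). On scaling limits and Brownian interlacements. Bull. Braz. Math. Soc., 44.

\bibitem{TWZ} Trevisan, D., Wang, F.-Y., Zhu, J.-X. (2024). Wasserstein asymptotics for empirical measures of diffusions on four dimensional closed manifolds. arXiv preprint.

\bibitem{Villani} Villani, C. (2009). Optimal transport: old and new. Springer.

\bibitem{WZ} Wang, F.-Y., Zhu, J.-X. (2023). Limit theorems in Wasserstein distance for empirical measures of diffusion processes on Riemannian manifolds. Ann. Inst. H. Poincar\'e Probab. Statist., 59.
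\end{thebibliography}
\end{document}
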